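\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}
\title{Smaller formulae for the majority function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\begin{abstract}
We prove that the number of ones among $n$ Boolean variables is
computable by formulae of size $O(n^{2.64})$ over the full binary
basis and $O(n^{3.41})$ over the standard basis. The previous
exponents were $2.84$ and $3.91$. The new bounds apply to the
majority function and to all other thresholds. For an arbitrary
symmetric function we obtain the exponents $2.77$ and $3.41$, and
for a bit of the product of two $n$-bit numbers $3.64$ and $4.41$.
We also lower Valiant's bound $O(n^{5.3})$ on the size of monotone
formulae for majority to $O(n^{4.64})$. The proofs are
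probabilistic and use random formulae that check their own answers.
\end{abstract}

\section{Introduction}

Let $B_2$ be the basis of all two-input Boolean functions and let
$B_0=\{\wedge,\vee,\neg\}$. The size of a formula is the number of
occurrences of variables in it, and $L_B(f)$ is the least size of a
formula for $f$ over the basis $B$, see~\cite{ju,we}. If $f$ has
several outputs, their sizes are added. We write
$|x|=x_1+\ldots+x_n$. The counting function $C_n$ outputs $|x|$ in
binary, and $L_B(S_n)$ is the maximum of $L_B(f)$ over the symmetric
functions $f$ of $n$ variables.

The classical formulae for $C_n$ are networks of carry save adders
(CSA's). Paterson, Pippenger and Zwick~\cite{ppz0,ppz,pz} showed how
to arrange such networks, and Sergeev~\cite{s12} made them smaller
by changing the encoding of intermediate bits. In~\cite{s14} he
recovered $|x|$ from its residues modulo a power of $2$ and a power
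of $3$. In~\cite{s16} he added a third source of information, an
approximate value of $|x|$, which made the bounds nonconstructive.
The exponents of $n$ obtained in these papers are listed below.
Those of~\cite{s16} are the best earlier ones that we know of.
\begin{center}
\begin{tabular}{l|cc|cc}
 & $L_{B_2}(C_n)$ & $L_{B_0}(C_n)$ & $L_{B_2}(S_n)$ & $L_{B_0}(S_n)$\\
\hline
\cite{ppz0,pz} & 3.13 & 4.57 & 3.30 & 4.85\\
\cite{s12}     & 3.06 & 4.54 & 3.23 & 4.82\\
\cite{s14}     & 3.03 & 4.47 & 3.04 & 4.48\\
\cite{s16}     & 2.84 & 3.91 & 2.95 & 4.01\\
this paper     & 2.64 & 3.41 & 2.77 & 3.41
\end{tabular}
\end{center}

\begin{theorem}\label{main}
The following bounds hold:
\begin{align*}
L_{B_2}(C_n)&=O(n^{2.64}), & L_{B_0}(C_n)&=O(n^{3.41}),\\
L_{B_2}(S_n)&=O(n^{2.77}), & L_{B_0}(S_n)&=O(n^{3.41}).
\end{align*}
The bounds for $C_n$ also hold for every threshold function
$[\,|x|\ge k\,]$. Each bit of the product of two $n$-bit numbers has
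formulae of size $O(n^{3.64})$ over $B_2$ and $O(n^{4.41})$
over~$B_0$.
\end{theorem}

We keep the scheme of~\cite{s16} and reduce the cost of the
approximation. Put
$$ \alpha=\frac{\log 2}{\log(\sqrt5-1)}<3.271. $$
Valiant's amplification method~\cite{va} compares $|x|$ with one
fixed threshold, up to an error $\eps n$, in size
$O(n^2\eps^{-\alpha})$. Read-once amplifiers cannot do
better~\cite{bo,dz}. We compute the value of $|x|$ itself, up to the
same error, in size $n^{2+o(1)}\eps^{-\beta}$, where $\beta=1.78$
over $B_2$ and $\beta=2.14$ over $B_0$.

There are two new steps. First, a random formula can output all
digits of an estimate for essentially the cost of a single
comparison. Second, estimates for nested blocks of variables can be
tested against one another, so that a wrong answer is never
accepted. It then suffices that on each input \emph{one} of $n$
random trials succeeds, and no vote among the trials is needed.
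Testing an answer against answers for smaller instances is an idea
from program checking~\cite{blr}, and the random choices are fixed
by Adleman's argument~\cite{ad}. A cover by random tests that never
accept wrongly also underlies the recent constant-depth circuits for
majority~\cite{lr}. We claim no novelty for our CSA's: the binary
ones come from~\cite{dkky,s12}, and the use of ternary ones
follows~\cite{s14}.

Random trials that never accept wrongly can also be made monotone.
This improves Valiant's bound $O(n^{5.3})$~\cite{va}.

\begin{theorem}\label{mono}
Every threshold function $[\,|x|\ge k\,]$, $1\le k\le n$, has a
formula of size $O(n^{4.64})$ over $\{\wedge,\vee\}$.
\end{theorem}

\section{Formulae for approximate counting}

We allow constants in formulae, since they can be eliminated, and we
assume that $n$ is a power of two. A \emph{random formula of size
$S$} is a distribution on formulae (with several outputs) of size at
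most $S$. Probabilities refer to an arbitrary fixed input.

Consider $t^{O(1)}$ binary numbers of length $t^{O(1)}$. Their sum,
product and median, comparison, division with remainder, and
evaluation of a polynomial of degree $t^{O(1)}$ all have circuits of
depth $O(\log^2t)$, see~\cite{we}. Hence a bounded number of rounds
of these operations increases the size of formulae by a factor
$2^{O(\log^2t)}$. We call such a computation \emph{short
arithmetic}. For $t=O(\log n)$ the factor is $n^{o(1)}$. In
particular, the failure probability of an estimate can be reduced
from $1/4$ to $2^{-t}$ by short arithmetic, namely by taking the
median of $O(t)$ independent copies.

The \emph{density} of a string $x\in\{0,1\}^m$ is $|x|/m$.

\begin{lemma}\label{est}
For all $m$ and $t\ge2$ there is a random formula over $B_0$ of size
$2^{\alpha t+O(\log^3t)}$ which outputs a multiple of $2^{-t}$ in
$[0,1]$ that, with probability at least $3/4$, is within $2^{-t}$ of
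the density of $x\in\{0,1\}^m$.
\end{lemma}

\begin{proof}
Let $E(t)\ge1$ be the least size that suffices for all $m$. It is
finite, because a sample of $O(4^t)$ variables is enough. Such an
estimator can be applied to a list of formulae of any length; its
size is then multiplied by the largest size in the list. We derive a
recurrence for $E(t)$.

\smallskip\noindent
{\it Step 1: the amplifier and its inverse.}
Put $\varphi=(\sqrt5-1)/2$ and $\lambda=2\varphi$, so that
$\lambda^\alpha=2$. If a string $z$ has density $\rho$, then the
list of all $\ov{z_iz_j}$, over ordered pairs $(i,j)$, has density
$g(\rho)=1-\rho^2$. The point $\varphi$ is fixed by $g$.

Consider the inverse map $\psi(w)=\sqrt{1-w}$ on the complex disc
$D=\{|w-\varphi|\le1/10\}$. On this disc
$\operatorname{Re}\psi(w)\ge\sqrt{\operatorname{Re}(1-w)}>0.53$, so
$$ |\psi(w)-\varphi|=\frac{|w-\varphi|}{|\psi(w)+\varphi|}
   \le0.9\,|w-\varphi|. $$
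Thus the iterates $\psi^j$ are analytic on $D$ and satisfy
$|\psi^j(w)-\varphi|\le0.9^j/10$. By the chain rule,
$|(\psi^k)'(w)|=\prod_{j=1}^k|2\psi^j(w)|^{-1}$. Since $\sum0.9^j$
converges, there is an absolute constant $K\ge1$ with
\begin{equation}\label{dist}
K^{-1}\lambda^{-k}\le|(\psi^k)'(w)|\le K\lambda^{-k}
\qquad(w\in D,\ k\ge0).
\end{equation}
Also $|\psi^k|\le1$ on $D$, so the $i$-th Taylor coefficient of
$\psi^k$ at $\varphi$ has modulus at most $10^i$. Therefore, on the
real segment $|w-\varphi|\le1/20$ and uniformly in $k$, the function
$\psi^k$ is approximated within $2^{-s}$ by a polynomial of degree
$O(s)$ with $O(s)$-bit coefficients. So it can be evaluated by short
arithmetic.

\smallskip\noindent
{\it Step 2: densities close to $1/2$.}
Let $0\le r\le s=O(t)$ be integers, $s\ge2$. Suppose the density
$\zeta$ of a string is promised to satisfy $|\zeta-1/2|\le2^{-r}$.
We claim that $\zeta$ can be estimated within $2^{-s}$, with
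probability at least $3/4$, in size
\begin{equation}\label{zoom}
2^{\alpha r+O(\log^2t)}E(s'),\qquad\text{where } s'\le s-r+O(1).
\end{equation}
If $2^r<40K$, take $s'=s$. Otherwise repeat the string and append
constants to obtain the density $\rho=\zeta/2+c$, where
$c\in[0,1/2]$ is a multiple of $2^{-r-1}$ with
$|c+1/4-\varphi|\le2^{-r-1}$. Then $|\rho-\varphi|\le2^{-r}$.

Let $k$ be the largest integer with $\lambda^k\le2^r/(40K)$. By the
lower bound in~(\ref{dist}), $\rho=\psi^k(w)$ for some real $w$ with
$|w-\varphi|\le1/40$. Passing $k$ times to the list of all
$\ov{z_iz_j}$, we get formulae of size at most $2^k\le2^{\alpha r}$
whose values have density $g^k(\rho)=w$. Estimate this density
within $2^{-s'}$, where $s'=s-r+c_0$ and $c_0\ge6$ is a constant. A
successful estimate $\tilde w$ satisfies
$|\tilde w-\varphi|\le1/20$, and by~(\ref{dist})
$$ |\psi^k(\tilde w)-\rho|\le K\lambda^{-k}2^{-s'}=O(2^{-s-c_0}). $$
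For $c_0$ large enough, it remains to evaluate
$2(\psi^k(\tilde w)-c)$ within $2^{-s-1}$ as in Step~1. This proves
the claim.

\smallskip\noindent
{\it Step 3: arbitrary densities.}
Put $J=2t+8$ and choose $y_1,\ldots,y_{2^J}$ independently and
uniformly among the variables. Let $\rho_j$ be the density of
$(y_1,\ldots,y_{2^j})$. By Chebyshev's inequality, $\rho_J$ is
within $2^{-t-2}$ of the density of $x$ except with probability at
most $1/64$. For $0\le j<J$ the string of literals
$$ (\ov y_1,\ldots,\ov y_{2^j},\,y_{2^j+1},\ldots,y_{2^{j+1}}) $$
has density $\zeta_j=1/2+\rho_{j+1}-\rho_j$. Hence
\begin{equation}\label{tele}
\rho_J=y_1+\sum_{0\le j<J}(\zeta_j-1/2).
\end{equation}
Whatever $x$ is, $\zeta_j$ has mean $1/2$ and variance at most
$2^{-j-3}$. Set
$$ e=\lceil\log_2J\rceil+2,\quad
   r_j=\max\{0,\lfloor j/2\rfloor-e\},\quad
   s_j=\min\{j+3,\,t+e\}. $$
Then $r_j\le s_j$. By Chebyshev's inequality again, the promises
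$|\zeta_j-1/2|\le2^{-r_j}$ hold for all $j$ except with probability
at most $J2^{-2e-3}\le1/64$.

Using fresh randomness, Step~2 and medians, estimate each $\zeta_j$
within $2^{-s_j}$ with failure probability at most $1/(8J)$. If
$s_j=j+3$, round the estimate to the nearest multiple of $2^{-j-1}$;
this gives $\zeta_j$ exactly. Otherwise the error is at most
$2^{-t-2}/J$. Substitute the results into~(\ref{tele}) and take the
nearest multiple of $2^{-t}$ in $[0,1]$. With probability greater
than $3/4$ the total error is at most
$2^{-t-2}+2^{-t-2}+2^{-t-1}=2^{-t}$.

To bound the size, note that $s_j\le t+O(\log t)$ and
$$ s_j-r_j\le\min\{j,t\}-j/2+O(\log t)\le t/2+O(\log t). $$
Let $\Delta(t)=\max_{2\le s\le t}(\log_2E(s)-\alpha s)$. For large
$t$ the bound~(\ref{zoom}) gives
$$ \log_2E(t)\le\alpha t+\Delta(\lfloor2t/3\rfloor)+O(\log^2t). $$
Hence $\Delta(t)=O(\log^3t)$.
\end{proof}

The next lemma removes the randomness. From now on $B$ is $B_0$ or
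$B_2$.

\begin{lemma}\label{check}
Let $\sigma>1$ and $\beta\ge\alpha(1-1/\sigma)$. Suppose that random
formulae over $B$ of size $m^{\sigma+o(1)}$ compute $C_m$ with
probability at least $3/4$. Then for $n^{-2}\le\eps\le1$ there is a
formula over $B$ of size $n^{2+o(1)}\eps^{-\beta}$ whose value is
within $\eps n$ of $|x|$ for every $x\in\{0,1\}^n$.
\end{lemma}

\begin{proof}
Let $\delta$ be the largest power of two not exceeding
$\eps/(2\log_2n)$. Halve the set of variables repeatedly to get a
complete binary tree of blocks. To each block $A$ we attach an
estimate $u_A$, of $O(\log n)$ bits, for the number of ones in it.
For $A=\{x_i\}$ put $u_A=x_i$. For $|A|=m\ge2$ take the smaller of
two random formulae: the one assumed in the statement, and $m$ times
the estimate of Lemma~\ref{est} with accuracy $\delta$. After taking
a median, the error of $u_A$ exceeds $\delta m$ with probability at
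most $1/(2n)$. The size of $u_A$ is at most
\begin{equation}\label{block}
n^{o(1)}\min\{m^\sigma,\eps^{-\alpha}\}
\le n^{o(1)}(m^\sigma)^{1/\sigma}(\eps^{-\alpha})^{1-1/\sigma}
\le n^{o(1)}m\,\eps^{-\beta},
\end{equation}
uniformly in $m$ and $\eps$.

Let $U$ be the estimate at the root. Let $F$ be the conjunction of
the tests
$$ |u_A-u_{A'}-u_{A''}|\le2\delta|A| $$
over all $n-1$ blocks $A$ with $|A|\ge2$, where $A'$ and $A''$ are
the halves of $A$. Each $u_A$ is drawn once, and the same formula is
used wherever it occurs. There are $n/m$ blocks of length $m$, so
by~(\ref{block}) both $F$ and $U$ have size at most
$n^{1+o(1)}\eps^{-\beta}$.

If every $u_A$ has error at most $\delta|A|$, all tests are passed.
So $F(x)=1$ with probability greater than $1/2$. On the other hand,
for \emph{any} outcome of the random choices, $F(x)=1$ implies
$$ \bigl|U(x)-|x|\bigr|=\Bigl|\sum_A(u_A-u_{A'}-u_{A''})\Bigr|
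   \le2\delta n\log_2n\le\eps n. $$

Take $n$ independent pairs $(F_i,U_i)$. A given input is rejected by
all $F_i$ with probability less than $2^{-n}$. So we can fix the
pairs in such a way that every input is accepted by some $F_i$. The
required formula, written bitwise, is
$$ F_1U_1\vee\ov F_1\bigl(F_2U_2\vee\ov F_2(\cdots
   \vee\ov F_{n-1}U_n)\bigr). $$
Each $F_i$ occurs at most twice in each of its $O(\log n)$ outputs.
\end{proof}

Already the choice $\sigma=\alpha$, $\eps=1/(3n)$ gives
$L_{B_0}(C_n)=O(n^{4.271})$, without any network of CSA's. To go
further we use residues twice: to lower $\sigma$, and to permit a
larger $\eps$.

Call a pair $(a,b)$ of positive numbers \emph{$q$-admissible} over
$B$ if, for $l=O(\log n)$, the residue $|x|\bmod q^l$ has formulae
of size $n^{a+o(1)}q^{bl}$. A \emph{profile} is a function
$$ \kappa(c)=\frac{(c-a_2)_+}{b_2}+\frac{(c-a_3)_+}{b_3}, $$
where $(a_q,b_q)$ is $q$-admissible and $z_+=\max\{z,0\}$. By the
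Chinese remainder theorem and short arithmetic, size $n^{c+o(1)}$
suffices to compute $|x|\bmod M$ for some $M=2^k3^l$ with
$n^{\kappa(c)}/6\le M\le n^{\kappa(c)}$.

\begin{lemma}\label{crit}
Let $\kappa'$ and $\kappa$ be profiles over $B$, and let $\sigma>1$
and $\beta$ satisfy
\begin{equation}\label{sig}
\kappa'(\sigma)+\sigma/\alpha\ge1,\qquad
\beta\ge\alpha(1-1/\sigma).
\end{equation}
Put $H(c)=\kappa(c)+(c-2)_+/\beta$, and let $\gamma>2$ satisfy
$H(\gamma)=1$. Then
$$ L_B(C_n)\le n^{\gamma+o(1)},\quad L_B(S_n)\le n^{\Gamma+o(1)},
   \quad\Gamma=\max_{0\le c\le\gamma}\bigl(c+1-H(c)\bigr). $$
\end{lemma}

\begin{proof}
Short arithmetic recovers an integer from its residue modulo $M$ and
an estimate with error at most $M/3$. For $m$ variables take
$M=\Theta(m^{\kappa'(\sigma)})$ and obtain the estimate from
Lemma~\ref{est}. By~(\ref{sig}), accuracy
$\Theta(m^{-\sigma/\alpha})$ in the density is enough. So $C_m$ has
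random formulae of size $m^{\sigma+o(1)}$, and Lemma~\ref{check}
applies.

Now take $M=\Theta(n^{\kappa(\gamma)})$ and use Lemma~\ref{check}
with $\eps=M/(3n)=\Theta(n^{-(\gamma-2)/\beta})$. Both the residue
and the estimate have size $n^{\gamma+o(1)}$. The bound for $S_n$ is
proved in the Appendix.
\end{proof}

\section{Formulae over $B_2$}

It remains to find admissible pairs. We use CSA's to the base $q$
with two outputs, a sum $y_0$ and a carry $y_1$. Inputs and outputs
are small nonnegative integers, and the inputs add up to $y_0+qy_1$.

Each input and output has a \emph{type}. A type consists of an
encoding of the integer by a tuple of formulae, and a \emph{cost} of
such a tuple, which equals its total size up to constant factors. We
say that a CSA has input costs $X_i$ and output costs $Y_0,Y_1$ if,
for every $z>0$, inputs of cost at most $zX_i$ yield outputs of cost
at most $zY_0$ and $zY_1$. In all our examples
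$1\le X_i<\min\{Y_0,Y_1\}$, every type can encode zero, and the type
of the first input can encode a variable at cost at most~$1$.

\begin{lemma}\label{csa}
Let $a,b>0$. Suppose that for every type $\tau$
\begin{equation}\label{bal}
\sum_{\text{inputs $i$ of type }\tau}X_i^{1/a}\;>
\sum_{\text{outputs $j$ of type }\tau}(Y_j/q^{bj})^{1/a}.
\end{equation}
Then the pair $(a,b)$ is $q$-admissible.
\end{lemma}

This is a form of the method of~\cite{ppz0,ppz}; a proof is given in
the Appendix.

For $q=2$ we take the adder MDFA~\cite{dkky,s12}. Its inputs are
three bits $x_1,x_2,x_3$ and a sum $u+v$ of two bits, encoded as
$(d,v)$ with $d=u\oplus v$. The sum output is a bit, and the carry
is a pair $(d',v')$ in the same encoding:
\begin{gather*}
y_0=x_1\oplus x_2\oplus x_3\oplus d,\qquad
v'=(x_1\oplus x_3)(x_2\oplus x_3)\oplus x_3,\\
d'=\bigl((x_1\oplus x_3)\vee(x_2\oplus x_3)\bigr)\oplus
   (x_1\oplus x_2\oplus x_3\oplus v)\,\ov d.
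\end{gather*}
Here $v'$ and $d'\oplus v'$ are the carries of two successive full
adders.

The cost of a bit is its size. The cost of a pair whose components
have sizes $L_d,L_v$ is $\max\{L_d/P,\,L_v/V\}$, with parameters $P$
and $V$. Give the inputs the costs $2,2,1,1$. Then $y_0,v',d'$ have
sizes at most $5+P$, $7$ and $11+P+V$. So~(\ref{bal}) reads
$$ (1+2^{1+1/a})^a>5+P,\qquad 2^b>\max\{7/V,\,(11+P+V)/P\}. $$
Both conditions hold for the following values.
\begin{center}
\begin{tabular}{cc|cc|ccc}
$a$ & $b$ & $P$ & $V$ & $(1+2^{1+1/a})^a$ & $2^b$ & maximum\\
\hline
1.4  & 2.5  & 2.65 & 1.25 & $>7.659$  & $>5.65$ & $<5.63$\\
1.75 & 1.66 & 6.17 & 2.23 & $>11.175$ & $>3.16$ & $<3.15$
\end{tabular}
\end{center}

For $q=3$ there is only one type. A digit $u\in\{0,1,2\}$ is encoded
by the three indicators $u^k=[u=k]$, with upper indices taken modulo
$3$. Its cost is the largest of their sizes. The CSA takes four
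digits $u_1,\ldots,u_4$ of cost $1$. Applying the identity
$$ [u+v\equiv k \!\!\pmod 3]
   =\ov{(u^0\oplus v^k)}\;\ov{(u^1\oplus v^{k-1})} $$
on two levels, we get $Y_0=16$.

For the carry put $e_i=\ov{u_i^0}$ and $f_i=u_i^2$. The functions
$G_k=[u_1+u_2\ge k]$ are
$$ G_1=e_1\vee e_2,\qquad G_2=e_1e_2\vee f_1\vee f_2,\qquad
   G_3=e_1f_2\vee f_1e_2. $$
Define $G'_k$ in the same way from $u_3,u_4$. Then
\begin{equation}\label{carry}
y_1^0=\ov{G_3\vee G_2G'_1\vee G_1G'_2\vee G'_3}
\end{equation}
has size at most $20$. Exchanging $u_i^0$ and $u_i^2$ turns it into
a formula for $y_1^2$. Reducing $u_1+\ldots+u_4=y_0+3y_1$ modulo $2$
gives
$$ y_1^1=u_1^1\oplus u_2^1\oplus u_3^1\oplus u_4^1\oplus y_0^1, $$
again of size at most $20$. So $Y_1=20$, and for $16^{1/a}<4$
condition~(\ref{bal}) reads
$$ 3^b>20\,(4-16^{1/a})^{-a}. $$
It holds for $(a,b)=(2.04,\,6.9)$, where the two sides are separated
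by $1930$, and for $(a,b)=(2.16,\,4.58)$, where they are separated
by $153$.

We have obtained the profiles
$$ \kappa'(c)=\frac{(c-1.4)_+}{2.5}+\frac{(c-2.04)_+}{6.9},\quad
   \kappa(c)=\frac{(c-1.75)_+}{1.66}+\frac{(c-2.16)_+}{4.58}. $$
Conditions~(\ref{sig}) hold with $\sigma=2.19$ and $\beta=1.78$,
because $\kappa'(\sigma)+\sigma/\alpha>1.007$ and
$\alpha(1-1/\sigma)<1.778$. Further, $H(2)<1$ and
$$ H(2.64)=\frac{0.89}{1.66}+\frac{0.48}{4.58}+\frac{0.64}{1.78}
   >1.0004. $$
Thus $2<\gamma<2.64$, and Lemma~\ref{crit} gives
$L_{B_2}(C_n)=O(n^{2.64})$.

For symmetric functions, apply Lemma~\ref{crit} with $\kappa'$ in
both roles. The slope of $H$ is then less than $1$ for $c<2.04$ and
greater than $1$ for $c>2.04$. Hence
$$ \Gamma=3.04-\frac{0.64}{2.5}-\frac{0.04}{1.78}<2.762, $$
and $L_{B_2}(S_n)=O(n^{2.77})$.

\section{Formulae over $B_0$}

For $q=2$ we take the adder SFA$_5$~\cite{s12}. Its inputs are three
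bits $x_1,x_2,x_3$ and a number $u\in\{0,1,2\}$ encoded by the pair
$u_1=[u\ge1]$, $u_2=[u\ge2]$. The sum output is
$y_0=\chi\ov\omega\vee\ov\chi\omega$, where
$$ \chi=x_1(\ov u_1\vee u_2)\vee\ov x_1u_1\ov u_2,\qquad
   \omega=x_2\ov x_3\vee\ov x_2x_3. $$
The carry is the pair that tells whether the total is at least $2$
and at least~$4$:
\begin{align*}
u'_1&=x_1u_1\vee u_2\vee(x_1\vee u_1)(x_2\vee x_3)\vee x_2x_3,\\
u'_2&=(x_1u_1\vee u_2)x_2x_3\vee x_1u_2(x_2\vee x_3).
\end{align*}
Let the cost of a pair be the larger of its two sizes divided by a
parameter $P$, and give all inputs the cost $1$. Then $Y_0=12+8P$
and $Y_1=3+6/P$. Condition~(\ref{bal}) requires $3^a>Y_0$ and
$2^b>Y_1$. A suitable $P$ exists if $3^a>12$ and
$$ 2^b>3+\frac{48}{3^a-12}. $$
This holds for $(a,b)=(2.4,\,4.78)$, where the sides are separated
by $27.45$, and for $(a,b)=(2.56,\,3.74)$, where they are separated
by $13.34$.

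For $q=3$ we use the four-digit CSA of the previous section with a
different cost. A digit whose indicators have sizes $L_0,L_1,L_2$
now costs
$$ \max\{L_0,\;L_2,\;(L_0+L_1+L_2)/3\}. $$
Let the inputs have cost $1$. By the identity
$$ [u+v\equiv k \!\!\pmod 3]=u^0v^k\vee u^1v^{k-1}\vee u^2v^{k-2}, $$
each indicator of a sum of two inputs has size at most $6$, and so
$Y_0=36$. Formula~(\ref{carry}) is over $B_0$ and does not involve
the $u_i^1$. Hence $y_1^0$ and $y_1^2$ have size at most $20$, and
$y_1^1=\ov{y_1^0\vee y_1^2}$ has size at most $40$. So $Y_1=80/3$,
and for $36^{1/a}<4$ condition~(\ref{bal}) reads
$$ 3^b>\frac{80}3\,(4-36^{1/a})^{-a}. $$
It holds for $(a,b)=(2.64,\,8.22)$, where the sides are separated by
$8300$, and for $(a,b)=(2.82,\,5.12)$, where they are separated by
$277$.

The resulting profiles are
$$ \kappa'(c)=\frac{(c-2.4)_+}{4.78}+\frac{(c-2.64)_+}{8.22},\quad
   \kappa(c)=\frac{(c-2.56)_+}{3.74}+\frac{(c-2.82)_+}{5.12}. $$
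Conditions~(\ref{sig}) hold with $\sigma=2.87$ and $\beta=2.14$,
because $\kappa'(\sigma)+\sigma/\alpha>1.003$ and
$\alpha(1-1/\sigma)<2.132$. Further, $H(2)=0$ and
$$ H(3.41)=\frac{0.85}{3.74}+\frac{0.59}{5.12}+\frac{1.41}{2.14}
   >1.001, $$
so $2<\gamma<3.41$. The slope of $H$ never exceeds
$1/3.74+1/5.12+1/2.14<1$, and therefore $\Gamma=\gamma$. Thus both
$L_{B_0}(C_n)$ and $L_{B_0}(S_n)$ are $O(n^{3.41})$.

The remaining claims of Theorem~\ref{main} follow by standard
reductions, see the Appendix.

\section{Monotone formulae}

Here we prove Theorem~\ref{mono}. A comparator replaces two bits
$u,v$ by $uv$ and $u\vee v$. It preserves the number of ones, so the
conjunction of any $k$ distinct outputs of a comparator network can
be true only if $|x|\ge k$. This takes the place of the tests in
Lemma~\ref{check}.

Our network consists of repeated butterfly tournaments, which
Leighton and Plaxton~\cite{lp} used to sort most permutations. The
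butterfly on $N=2^t$ wires has $t$ rounds. Round $i$ compares the
wires whose indices differ only in bit $i$, and sends the
conjunction to the wire where this bit is $0$. Every output is a
monotone read-once formula of size $N$.

Let the inputs be independent and equal to $1$ with probability
$Z_0$. Two wires that meet at a comparator are then independent and
identically distributed. So the probabilities $z_1,\ldots,z_N$ that
the outputs equal $1$ are the values of $Z_t$ on the $N$
trajectories of the process
$$ Z_{i+1}=Z_i^2\quad\text{or}\quad Z_{i+1}=2Z_i-Z_i^2,
   \quad\text{each with probability }1/2. $$
This is Ar\i kan's polarization process for the erasure
channel~\cite{ar}. We use the following estimate of Mondelli,
Hassani and Urbanke~\cite{mhu} (their Lemma~6 for the erasure
channel, applied to the function $h$ constructed in the proof of
their Theorem~2). For any fixed $\xi\in(0,1)$ and $\mu>3.639$,
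uniformly in $Z_0\in[0,1]$,
\begin{equation}\label{polar}
\mathbb E\bigl[(Z_t(1-Z_t))^\xi\bigr]=O(2^{-t/\mu}).
\end{equation}

Given $0\le k\le N$, take $Z_0=k/N$. Call output $j$ \emph{low} if
$z_j<N^{-3}$, \emph{high} if $z_j>1-N^{-3}$, and \emph{undecided}
otherwise. By~(\ref{polar}) and Markov's inequality, there are
$O(N^{1-1/\mu+3\xi})$ undecided outputs. Put $\theta=1-1/3.64$, and
choose $\mu=3.6395$ and a small $\xi$. Then there is a constant
$N_*\ge16$ such that for $N\ge N_*$ at most $N^\theta/2$ outputs are
undecided.

The most likely number of ones among the independent inputs is $k$,
so it occurs with probability at least $1/(N+1)$. Hence, on a
uniformly random string with exactly $k$ ones, all low outputs are
$0$ and all high outputs are $1$, except with probability at most
$(N+1)N^{-2}\le2/N$.

Now start with $N_0=n$ and $k_0=k$. At stage $i$ permute the $N_i$
current wires at random, apply the butterfly, and classify its
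outputs using $k_i$. Mark the high outputs, and set both the high
and the low outputs aside. Pad the undecided ones with zero wires to
a power of two $N_{i+1}\le N_i^\theta$. Let $k_{i+1}$ be $k_i$ minus
the number of high outputs. The numbers $N_i,k_i$ do not depend on
the permutations. Also $0\le k_{i+1}\le N_{i+1}$, since the event of
the previous paragraph has positive probability. As soon as
$N_i<N_*$, sort the remaining wires and mark the $k_i$ largest.

Exactly $k$ wires have been marked. Let $F$ be their conjunction. If
$|x|<k$, then $F(x)=0$ for every choice of permutations. If $|x|=k$,
then $F(x)=1$ with probability at least
$$ 1-\sum_{N_i\ge N_*}2/N_i\ge1-4/N_*>1/2. $$
By monotonicity the same holds for $|x|>k$.

Stage $i$ marks at most $N_i$ wires, each of size at most
$N_0\cdots N_i$. As $N_j\le n^{\theta^j}$, their total size is at
most
$$ n^{\theta^i+(1-\theta^{i+1})/(1-\theta)}
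   =n^{3.64-1.64\,\theta^i}\le n^{3.64}/N_i. $$
The $N_i$ are distinct powers of two, and the final sorting
contributes $O(n^{3.64})$. So $F$ has size $O(n^{3.64})$. The
disjunction of $n$ independent copies of $F$ errs on a given input
with probability less than $2^{-n}$. Some choice of the copies is
therefore correct on all inputs, which proves Theorem~\ref{mono}.

\section*{Appendix}

The arguments collected here adapt known methods
\cite{kh,ppz0,ppz,s12} to the form in which we use them.

\medskip\noindent{\bf 1. Formulae for residues (Lemma~\ref{csa}).}

Put $p=1/a$ and $\nu=q^{bp}$. For $\Lambda>1$ let
$d_i=\lfloor\log_\Lambda X_i\rfloor$ and
$e_j=\lceil\log_\Lambda Y_j\rceil$. Then $0\le d_i<e_j$ for all
$i,j$. Since~(\ref{bal}) is strict, we can fix $\Lambda$ so close to
$1$ that for every type
\begin{equation}\label{round}
\sum_i\Lambda^{pd_i}>\sum_j\nu^{-j}\Lambda^{pe_j},
\end{equation}
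the sums being over the inputs and the outputs of that type.

For $0\le s<l$ and $k\ge0$ take
$\lfloor n\nu^s\Lambda^{-pk}\rfloor$ copies of the CSA with the
label $(s,k)$. Place input $i$ of such a copy at the \emph{site}
$(s,k+d_i)$, and output $j$ at the site $(s+j,k+e_j)$. A number at
the site $(s,h)$ has weight $q^s$.

Consider a site $(s,h)$ with $s<l$ that contains an output. Then
$h>d_i$ for all $i$. For each type, the site contains
$$ \text{at least }\ n\nu^s\Lambda^{-ph}\sum_i\Lambda^{pd_i}-O(1)
   \ \text{ inputs} $$
and
$$ \text{at most }\ n\nu^s\Lambda^{-ph}\sum_j\nu^{-j}\Lambda^{pe_j}
   \ \text{ outputs}. $$
By~(\ref{round}), all but $O(1)$ of these outputs can be connected
to distinct inputs of the same type at the same site. Do so at every
such site. The inputs of the $n$ copies labelled $(0,0)$ stay free,
since their sites contain no outputs. Feed $x_1,\ldots,x_n$ to the
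first inputs of these copies, and zeros to all other free inputs.

The coordinate $h$ increases through every CSA, so the network is
acyclic. By induction on $h$, a number at the site $(s,h)$ has cost
at most $\Lambda^h$. Indeed, the inputs of a copy labelled $(s,k)$
cost at most $\Lambda^{k+d_i}\le\Lambda^kX_i$, so its outputs cost
at most $\Lambda^kY_j\le\Lambda^{k+e_j}$.

Copies exist only for $\Lambda^k\le(n\nu^l)^a=n^aq^{bl}$. So every
output has size $O(n^aq^{bl})$, and only $O(\log^2n)$ outputs with
$s<l$ remain unconnected. Each CSA preserves the weighted sum, and
the outputs with $s=l$ contribute a multiple of $q^l$. Hence the
weighted sum of those $O(\log^2n)$ outputs is congruent to $|x|$
modulo $q^l$. Short arithmetic finds its residue.

\medskip\noindent{\bf 2. Symmetric functions (Lemma~\ref{crit}).}

As in~\cite{kh,ppz0}, we expand a function along the bits of a code
for $|x|$, taking the expensive bits first. Fix $\gamma'$ slightly
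larger than $\gamma$ and an integer $R$. For $0\le i\le R$ put
$c_i=i\gamma'/R$ and
$$ l_{q,i}=\Bigl\lfloor\frac{(c_i-a_q)_+}{b_q}\log_qn\Bigr\rfloor,
   \qquad
   h_i=\Bigl\lfloor\frac{(c_i-2)_+}{\beta}\log_2n\Bigr\rfloor, $$
where $(a_q,b_q)$, $q=2,3$, are the pairs that define $\kappa$.

In size $n^{c_i+o(1)}$ we can compute an integer $v_i$ within $1$ of
$2^{h_i}|x|/n$. If $h_i=0$, take $v_i=0$. Otherwise use
Lemma~\ref{check} with $\eps=2^{-h_i-1}$, scale and round. Since
$$ |v_i-2^{h_i-h_{i-1}}v_{i-1}|\le2^{h_i-h_{i-1}+1}, $$
the number $v_i$ is determined by $v_{i-1}$ and the residue
$v_i\bmod2^{h_i-h_{i-1}+3}$.

For $1\le i\le R$ let the word $w_i$ consist of three binary
numbers: this residue and, for $q=2,3$, the number formed by the
$q$-ary digits of $|x|$ in positions $l_{q,i-1},\ldots,l_{q,i}-1$.
The word $w_i$ has $(H(c_i)-H(c_{i-1}))\log_2n+O(1)$ bits and is
computed in size $n^{c_i+o(1)}$.

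Together the words determine $|x|$ modulo some
$M\ge n^{\kappa(\gamma')}/6$. They also determine $v_R$, and hence
$|x|$ up to an error $2n^{1-(\gamma'-2)/\beta}$. Since
$H(\gamma')>1$, for large $n$ they determine $|x|$.

So any symmetric function is a function of the bits of
$w_R,w_{R-1},\ldots,w_1$. Expand it along these bits, in this order,
by the rule $f=zf_1\vee\ov zf_0$. The $j$-th bit occurs at most
$2^j$ times, so the bits of $w_i$ occur
$O(n^{H(\gamma')-H(c_{i-1})})$ times in all. The size of the formula
is at most
$$ \sum_{i=1}^R n^{c_i+H(\gamma')-H(c_{i-1})+o(1)}. $$
As $R\to\infty$ and $\gamma'\to\gamma$, the largest exponent tends
to $\Gamma$.

\medskip\noindent{\bf 3. Thresholds and multiplication.}

A threshold function is obtained from $C_n$ by one comparison, so it
has size $n^{\gamma+o(1)}$.

To multiply two $n$-bit numbers, apply $C_n$ to each column of the
table of bit products. This leaves $O(\log n)$ summands of length
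$O(n)$. Then $O(\log\log n)$ layers of full adders reduce them to
two summands, whose bits $u_i,v_i$ have size $n^{\gamma+o(1)}$. The
carry recurrence $z_{i+1}=u_iv_i\vee(u_i\vee v_i)z_i$ expresses any
bit of the product through $O(n)$ occurrences of these bits. The
size is $n^{\gamma+1+o(1)}$.

We found $\gamma<2.64$ over $B_2$ and $\gamma<3.41$ over $B_0$.
These strict inequalities absorb the factors $n^{o(1)}$, and the
proof of Theorem~\ref{main} is complete.

\end{document}
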